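\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{ytableau}
\ytableausetup{centertableaux}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Xfv}{\mathfrak{X}}
\newcommand{\nil}{\mathfrak{nil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
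\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\type}{type}

\begin{document}

\title{On incidence relations in Springer fibers of type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The irreducible components of a Springer fiber of type A are indexed by standard Young tableaux. Kazhdan and Lusztig conjectured in 1979 that the pairs of components meeting in codimension one are the edges of the $W$-graph of a left cell. Our first result is that this fails for every Jordan type containing $(4,4,2,2)$.

We then show that it is NP-hard to decide whether a torus-fixed flag lies on a given component, and whether two given components meet. The latter holds already for smooth components and four Jordan blocks. Our main tool is a realization of certain components as conormal varieties made of square-zero matrices, whose tableaux we calculate from a general conormal vector, as in the work of Fresse and Nishiyama.
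\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{A Springer fiber and its irreducible components}
\label{section-1.1}
The object of this paper is the variety
\[
\B_x=\{F=(F_p)_{p=0}^N\in\Fl(V):x(F_p)\subset F_{p-1}\ \mbox{ for }p=1,\ldots,N\},
\]
where
\begin{itemize}
\item $V$ is a complex vector space of dimension $N$, and $\Fl(V)$ is its variety of complete flags;
\item $x\in\End(V)$ is nilpotent, with Jordan blocks of sizes $\lambda=(\lambda_1\geq\ldots\geq\lambda_n>0)$.
\end{itemize}
For an $x$-stable subspace $U$, let $\type(U)$ be the Young diagram whose rows are the sizes of the Jordan blocks of $x|_U$. Its first $c$ columns contain $\dim(U\cap\ker x^c)$ boxes. A flag $F\in\B_x$ gives a chain of diagrams $\type(F_p)$, that is, a standard tableau of shape $\lambda$. Let $\B^T$ be the set of flags with tableau $T$. By a theorem of Spaltenstein \cite{Spaltenstein}, the closures $\K^T:=\overline{\B^T}$ are the irreducible components of $\B_x$, and they all have dimension $\sum_a(a-1)\lambda_a$.

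There are three classical questions on the way these components fit together.
\begin{itemize}
\item[(A)] Which pairs of components meet in codimension one?
\item[(B)] Which flags adapted to a Jordan basis lie on a given component?
\item[(C)] Which pairs of components meet at all?
\end{itemize}

Let $\Gamma_\lambda$ be the graph on the standard tableaux of shape $\lambda$ in which $S$ and $T$ are joined when $\dim(\K^S\cap\K^T)=\dim\B_x-1$. In answer to (A), Kazhdan and Lusztig \cite[\S6.3]{KL} conjectured that $\Gamma_\lambda$ is the graph underlying the $W$-graph of a left cell of the symmetric group $\mathfrak{S}_N$. This has been verified for hooks, for two rows and for two columns; see \cite{Fung}, \cite{MP2} and the account in \cite{Fresse-unified}.

Two neighboring statements are known to be false. McLarnan and Warrington \cite{MW} found an edge of weight greater than one in a left cell of $\mathfrak{S}_{16}$, whereas the original conjecture also predicted that all weights are one. Williamson \cite{Williamson}, using the singularity of Kashiwara and Saito \cite{KS}, showed that the classes of the components differ from the Kazhdan--Lusztig basis for $\mathfrak{S}_{12}$. Neither result compares the two sets of edges and, as far as we know, that comparison has remained open.

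Question (B) is the main problem of Fresse's paper \cite{Fresse-unified}, where it is solved for the same three families of shapes and related to (C). It also appears, for all cell closures, in Tymoczko's list of open questions \cite[\S6]{Tymoczko}. See \cite{GNST} for recent work on cell closures in the two-row case.

We obtain the following answers.
\begin{itemize}
\item The conjecture of Kazhdan and Lusztig is false. If $\lambda$ contains $(4,4,2,2)$, then $\Gamma_\lambda$ contains a triangle, so it is not even abstractly isomorphic to the graph of a left cell (Theorem \ref{T2}).
\item Questions (B) and (C) are NP-hard (Theorem \ref{T3}). Thus, unless $\mathrm{P}=\mathrm{NP}$, no criterion on tableaux which can be tested in polynomial time answers either of them.
\end{itemize}

\subsection{Conormal varieties and Jordan types}
\label{section-1.2}
Our calculation of tableaux has a parallel in the generalized Steinberg theory of Fresse and Nishiyama \cite{FN}. They attach Young diagrams to an orbit in a multiple flag variety by taking the Jordan types of a general conormal vector. One factor of their variety is a Grassmannian, so the conormal direction is a linear space of matrices of square zero. This lets them reduce the powers which define the Jordan types to manageable expressions \cite[\S4]{FN}.

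We take general conormal vectors to subvarieties which need not be orbit closures, and we read the result inside a Springer fiber. Let $E=\C^n$ and $\Xfv=\Fl(E)^m$. Through the trace form, the cotangent spaces at a flag $\cE=(E_a)_{a=0}^n$ and at a point $W$ of a Grassmannian are
\begin{align*}
\nil(\cE)&=\{\xi\in\End(E):\xi(E_a)\subset E_{a-1}\ \mbox{ for all }a\},\\
\nil(W)&=\{\xi\in\End(E):\im\xi\subset W\subset\ker\xi\}.
\end{align*}
Let $\partial$ be an indeterminate and put
\begin{equation}
\label{Y}
\cY=\{(\cE^j,\xi_j)_{j=1}^m\in T^*\Xfv:(\partial-\xi_m)\cdots(\partial-\xi_1)=\partial^m\}.
\end{equation}
We will see that $\cY$ is an open subset of the Springer fiber for $n$ Jordan blocks of size $m$. The equation in (\ref{Y}) certainly holds when
\begin{equation}
\label{square-zero}
\xi_1+\cdots+\xi_m=0\qquad\mbox{and}\qquad \xi_i\xi_j=0\quad\mbox{for all }i,j.
\end{equation}
Hence a subvariety of $\Xfv$ whose conormal vectors satisfy (\ref{square-zero}) gives a component. Two tangent hypersurfaces of this kind settle (A). The variety of $m$-tuples of lines with a common transversal subspace settles (B).

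For (C) we use a simpler operation, which adds one column to a tableau. It is reminiscent of the multiplication by vertical tableaux in \cite[\S2.3]{FN}, but this part of the argument needs no conormal varieties.

\section{Main results}

\subsection{Combinatorial notation on words and tableaux}
\label{section-2.1}
We write $[k]=\{1,\ldots,k\}$. The \emph{word} $\bw(T)$ of a standard tableau $T$ has as its $p$-th letter the number of the row which contains $p$. A word is of this form exactly when it is a lattice word, i.e., when each prefix contains at least as many letters $a$ as letters $a+1$, for all $a$. A \emph{column strip} is a skew diagram with at most one box in each row.

\medskip
\paragraph{\bf Coordinate flags}
Fix a Jordan basis $(e_{a,c})$ of $V$, where $a\in[n]$, $c\in[\lambda_a]$, $x(e_{a,c})=e_{a,c-1}$ and $e_{a,0}=0$. Let $\bu=u_1\cdots u_N$ be a word of content $\lambda$, which means that the letter $a$ occurs $\lambda_a$ times. It defines the \emph{coordinate flag} $F(\bu)\in\B_x$, given by
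\[
F(\bu)_p=\langle e_{a,c}:c\leq\#\{q\leq p:u_q=a\}\rangle .
\]
Clearly $F(\bw(T))\in\B^T$. We use two facts from \cite[\S2.2]{Fresse-unified}.
\begin{itemize}
\item[(F1)] The coordinate flags are the fixed points of an action of $\C^*$ on $\B_x$. Hence two components meet if and only if they share a coordinate flag.
\item[(F2)] For standard tableaux $S,T$ of shape $\lambda$, we have $\B^S\cap\K^T\neq\emptyset$ if and only if $F(\bw(S))\in\K^T$.
\end{itemize}

\medskip
\paragraph{\bf Nested patterns}
A \emph{nested pattern} is a noncrossing set partition $\pi$ of $[N]$ such that $\#B\geq\#B'$ whenever the block $B$ lies between two elements of the block $B'$. Let $T_\pi$ be the tableau obtained by putting the $a$-th smallest element of each block in row $a$, and sorting the rows. Its word is a shuffle of words $12\cdots k$, so it is standard. Its column lengths are the sizes of the blocks.

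A \emph{coloring} of $\pi$ is a word $\bu$ of length $N$ such that $\{u_p:p\in B\}=[\#B]$ for every block $B$.

\begin{example}
The partition $\pi=\{\{1,5\},\{2,3,4\},\{6\}\}$ is a nested pattern, with $\bw(T_\pi)=112321$. The word $231211$ is one of its twelve colorings.
\end{example}

\subsection{Components attached to conormal varieties}
\label{section-2.2}
Let $E=\C^n$ with $n\geq2$. We realize the rectangular Jordan type $\lambda=(m^n)$ by
\[
V=E\otimes\C[t]_{<m},\qquad x=\partial=d/dt,
\]
where $\C[t]_{<m}$ is the space of polynomials of degree less than $m$. We take the Jordan basis $e_{a,c}=e_a\,t^{c-1}/(c-1)!$. A point $\cE=(\cE^1,\ldots,\cE^m)\in\Xfv$ gives the flag $F(\cE)\in\B_x$ defined by
\[
F(\cE)_{(j-1)n+a}=(E\otimes\C[t]_{<j-1})\oplus E^j_a\,t^{j-1}.
\]

The \emph{conormal variety} $\Con(Y)$ of a closed irreducible subvariety $Y$ of a smooth variety is the closure of the conormal bundle to the smooth locus of $Y$. Let $Y\subset\Gr(E,2)^m$ be closed and irreducible. We call $Y$ \emph{admissible} if every point $(W_j,\xi_j)_{j=1}^m$ of $\Con(Y)$ satisfies (\ref{square-zero}). It is enough to check this on a dense subset.

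For a general point of $\Con(Y)$, put $\eta_j=\xi_1+\cdots+\xi_j$ and
\begin{equation}
\label{ranks}
\rho_j=\rank\eta_j,\qquad \alpha_j=\dim\eta_j(W_j),\qquad \beta_j=\dim(\im\eta_j+W_j)/W_j.
\end{equation}
Since $\xi_j\in\nil(W_j)$, one can replace $\eta_j$ by $\eta_{j-1}$ in the definitions of $\alpha_j$ and $\beta_j$. We define Young diagrams by listing their column lengths:
\begin{align}
\lambda^{(j)}&:\quad(\underbrace{n,\ldots,n}_{j-1},\ n-\rho_j,\ \rho_j), \label{lambda-j}\\
\mu^{(j)}&:\quad(\underbrace{n,\ldots,n}_{j-2},\ n-\beta_j,\ 2+\beta_j-\alpha_j,\ \alpha_j)\qquad(j\geq2). \label{mu-j}
\end{align}
Let $\mu^{(1)}$ be a single column of length $2$.

\begin{theorem}
\label{T1}
Let $Y\subset\Gr(E,2)^m$ be admissible, and let $\widetilde Y\subset\Xfv$ be its inverse image under $\cE\mapsto(E^1_2,\ldots,E^m_2)$.
\begin{enumerate}
\item The successive differences in the chain
\[
\emptyset\subset\mu^{(1)}\subset\lambda^{(1)}\subset\mu^{(2)}\subset\cdots\subset\mu^{(m)}\subset\lambda^{(m)}=(m^n)
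\]
are column strips. Let $T(Y)$ be the standard tableau obtained by numbering these strips in turn, each from top to bottom.
\item There is an open embedding $\Psi:\cY\to\B_x$, independent of $Y$, such that $\Psi^{-1}(\K^{T(Y)})=\Con(\widetilde Y)$.
\item For $\cE\in\Xfv$, we have $F(\cE)\in\K^{T(Y)}$ if and only if $\cE\in\widetilde Y$.
\end{enumerate}
\end{theorem}

This theorem is proved in Section \ref{section-3}.

\subsection{Intersections in codimension one}
\label{section-2.3}
By the definition in \cite[\S1]{KL}, an edge of the $W$-graph of a left cell joins two permutations of opposite signs. Every such graph is therefore bipartite.

\begin{theorem}
\label{T2}
\begin{enumerate}
\item For $\lambda=(4,4,2,2)$, the components attached to
\[
T_0={\scriptsize\ytableaushort{137{11},248{12},59,6{10}}}\,,\qquad
T_1={\scriptsize\ytableaushort{137{11},258{12},49,6{10}}}\,,\qquad
T_2={\scriptsize\ytableaushort{1357,249{11},68,{10}{12}}}
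\]
meet pairwise in codimension one.
\item If $\lambda$ contains $(4,4,2,2)$, then $\Gamma_\lambda$ contains a triangle. In particular, $\Gamma_\lambda$ is not isomorphic to the graph underlying the $W$-graph of any left cell.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{section-4.1}.

\begin{remark}
(a) One can name an edge which is missing from the $W$-graph. By \cite{Reifegerste}, the sign of the permutation with Robinson--Schensted tableaux $(P,Q)$ is, up to a factor depending only on the shape, $(-1)^{i(P)+i(Q)}$, where $i(P)$ is the number of inversions of $\bw(P)$. We have $i(T_0)=19$ and $i(T_2)=11$. So $T_0$ and $T_2$ are not joined in any left cell, although their descent sets are different.

(b) Melnikov and Pagnon \cite{MP1} ask whether, for every edge $\{S,T\}$ of $\Gamma_\lambda$, there is a tableau $P$ such that the permutations attached to $(P,S)$ and $(P,T)$ differ by a simple reflection. By (a), the answer is no.
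\end{remark}

\subsection{Coordinate flags and nonempty intersections}
\label{section-2.4}
Let $n=2r$ with $r\geq2$, and let $m\geq2r+4$. We consider
\[
Y_{r,m}=\{(W_j)\in\Gr(E,2)^m:\exists X\in\Gr(E,r)\mbox{ such that }X\cap W_j\neq0\mbox{ for all }j\}.
\]

\begin{proposition}
\label{P1}
\begin{enumerate}
\item The variety $Y_{r,m}$ is admissible, with
\begin{gather*}
\rho_j=\min(j,\,m-j,\,r),\qquad \alpha_j=\min(j-1,\,m-j,\,1),\\
\beta_j=\min(j-1,\,m-j,\,r-1).
\end{gather*}
\item Let $\bu=\bu^1\cdots\bu^m$, where $\bu^j$ is a permutation of $[2r]$ whose first two letters are $a_j,b_j$. Then $F(\bu)\in\K^{T(Y_{r,m})}$ if and only if some subset of $[2r]$ with $r$ elements meets every pair $\{a_j,b_j\}$.
\end{enumerate}
\end{proposition}

\begin{example}
For $r=2$ and $m=8$, we get the variety of $8$-tuples of lines in $\mathbb{P}^3$ with a common transversal. The word of its tableau is
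\[
1213\ \,1224\ \,1324\ \,1324\ \,1324\ \,1324\ \,1334\ \,2434.
\]
\end{example}

In the next statement, a tableau is given by its word, and hardness refers to polynomial-time many-one reductions.

\begin{theorem}
\label{T3}
Each of the following problems is NP-hard.
\begin{enumerate}
\item Given a standard tableau $T$ of rectangular shape $\lambda$ and a word $\bu$ of content $\lambda$, decide whether $F(\bu)\in\K^T$.
\item Given standard tableaux $S,T$ of the same shape, decide whether $\B^S$ meets the closure of $\B^T$.
\item Given standard tableaux $S,T$ of the same shape, decide whether $\K^S$ meets $\K^T$.
\end{enumerate}
Moreover, problem {\rm (3)} is NP-complete when restricted to tableaux with four rows which come from nested patterns. The components attached to these tableaux are smooth.
\end{theorem}

Proposition \ref{P1} and parts (1)--(2) of the theorem are proved in Section \ref{section-4.2}. The rest is proved in Section \ref{section-5}.

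\section{On the conormal description of components}
\label{section-3}

This section contains the proof of Theorem \ref{T1}. After a lemma on general flags, we construct $\Psi$ in Section \ref{section-3.2} and calculate Jordan types in Section \ref{section-3.3}.

\subsection{A preliminary lemma}
The following fact is standard. We include the argument because it is used again in Section \ref{section-5}.

\begin{lemma}
\label{L-strip}
Let $U\subset U'$ be subspaces with $x(U')\subset U$. Then $\type(U')\setminus\type(U)$ is a column strip. Along a general complete flag between $U$ and $U'$, its boxes are added from top to bottom.
\end{lemma}

\begin{proof}
The diagram $\type(U)$ contains $\type(x(U'))$, which is $\type(U')$ with each row shortened by one box. This gives the first claim.

Let $d=\dim U'/U$, and let $N_c$ be the image of $U'\cap\ker x^c$ in $U'/U$. Then $\dim N_c$ is the number of boxes of the strip in the first $c$ columns. For $U\subset G\subset U'$ we have
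\[
\dim(G\cap\ker x^c)-\dim(U\cap\ker x^c)=\dim((G/U)\cap N_c).
\]
If $G/U$ is general of dimension $a$, this equals $\max(0,a+\dim N_c-d)$. So the boxes of the strip are added from the rightmost column to the leftmost. In a column strip, this is the order from top to bottom.
\end{proof}

\subsection{Factorizations of $\partial^m$}
\label{section-3.2}
We describe $x$-stable subspaces by monic matrix polynomials, as in the slices of Mirkovi\'c and Vybornov \cite{MV}. Let $\Omega\subset\B_x$ be the open set of flags $F$ such that, for every $j\in[m]$, the map
\begin{equation}
\label{initial}
F_{jn}\to E^{\oplus j},\qquad f\mapsto(f(0),f'(0),\ldots,f^{(j-1)}(0)),
\end{equation}
is bijective. For a point of $\cY$, consider the differential operators $g_0=1$ and $g_j=(\partial-\xi_j)\cdots(\partial-\xi_1)$. Put
\begin{equation}
\label{Psi}
F_{(j-1)n+a}=\{f\in V:g_jf=0,\ (g_{j-1}f)(0)\in E^j_a\}\qquad(j\in[m],\ 0\leq a\leq n).
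\end{equation}

\begin{lemma}
\label{L-chart}
Formula {\rm (\ref{Psi})} defines a $\GL(E)$-equivariant isomorphism of varieties $\Psi:\cY\to\Omega$. It sends the zero covector at $\cE$ to $F(\cE)$.
\end{lemma}

\begin{proof}
A solution $f\in E[[t]]$ of $g_jf=0$ is determined by its first $j$ Taylor coefficients, and these are arbitrary. The solutions form a $\partial$-stable space, which lies in $\ker g_m=\ker\partial^m=V$. The operator $g_{j-1}$ maps this space onto $\ker(\partial-\xi_j)=\{e^{t\xi_j}v:v\in E\}$, with kernel $\ker g_{j-1}$. Hence $f\mapsto(g_{j-1}f)(0)$ induces an isomorphism
\begin{equation}
\label{graded}
\ker g_j/\ker g_{j-1}\stackrel{\sim}{\longrightarrow}E
\end{equation}
which carries $\partial$ to $\xi_j$. It follows that (\ref{Psi}) is a flag in $\Omega$.

Conversely, let $F\in\Omega$. By (\ref{initial}), there is a unique monic $g_j\in\End(E)[\partial]$ of degree $j$ such that $(g_jf)(0)=0$ for all $f\in F_{jn}$. Applying this to the derivatives of $f$, we get $g_jf=0$. So $F_{jn}=\ker g_j$, by dimension, and $g_m=\partial^m$.

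Euclidean division gives $g_j=(\partial-\xi_j)g_{j-1}+h$, with $\xi_j\in\End(E)$ and $\deg h<j-1$. The operator $h$ annihilates $F_{(j-1)n}$, so $h=0$ by (\ref{initial}). Through (\ref{graded}), the flag $F$ induces a flag $\cE^j$ of $E$, and $\xi_j\in\nil(\cE^j)$. These data depend algebraically on $F$ and define the inverse of $\Psi$. The remaining claims are clear from (\ref{Psi}).
\end{proof}

\subsection{Jordan types -- proof of Theorem \ref{T1}}
\label{section-3.3}

\begin{proof}[Proof of Theorem \ref{T1}]
The variety $\Con(\widetilde Y)$ consists of the points $(\cE^j,\xi_j)_j$ such that $(E^j_2,\xi_j)_j\in\Con(Y)$. For such a point, (\ref{square-zero}) gives
\[
g_j=\partial^{j-1}(\partial-\eta_j),\qquad\eta_j^2=0,\qquad\eta_m=0.
\]
Thus $\Con(\widetilde Y)$ is a closed irreducible subset of $\cY$. Its dimension is $\dim\Xfv=mn(n-1)/2=\dim\B_x$. By Lemma \ref{L-chart}, the closure $\K$ of its image is a component of $\B_x$, and $\Psi^{-1}(\K)=\Con(\widetilde Y)$. The zero covector at $\cE$ lies in $\Con(\widetilde Y)$ exactly when $\cE\in\widetilde Y$. It remains to show (1) and to identify $\K$ with $\K^{T(Y)}$.

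Let $F$ be the image of a general point of $\Con(\widetilde Y)$. Fix $j$, and write $\eta=\eta_j$, $W=E^j_2$ and $f_i=f^{(i)}(0)$. As $\eta^2=0$, the space $F_{jn}$ is defined by the equations
\[
f_j=\eta f_{j-1},\qquad f_i=0\quad(i>j).
\]
Now $\ker\partial^c$ is the space of polynomials of degree less than $c$. Hence the first $j-1$ columns of $\type(F_{jn})$ have length $n$, and the next two have lengths $\dim\ker\eta$ and $\rank\eta$. This shows that $\type(F_{jn})=\lambda^{(j)}$.

The space $F_2$ consists of the constants in $E^1_2$, so its type is $\mu^{(1)}$. For $j\geq2$, the space $F_{(j-1)n+2}$ is cut out in $F_{jn}$ by the condition $f_{j-1}-\eta_{j-1}f_{j-2}\in W$. Since $\im\xi_j\subset W$, we may replace $\eta_{j-1}$ by $\eta$. So the elements of this space are given by
\begin{equation}
\label{middle}
(f_{j-2},f_{j-1},f_j)=(v,\ \eta v+w,\ \eta w)\qquad(v\in E,\ w\in W),
\end{equation}
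the lower coefficients being arbitrary and the higher ones zero.

In the type of this space, the first $j-2$ columns have length $n$. Column $j-1$ has length $\dim\eta^{-1}(W)=n-\beta_j$, and column $j+1$ has length $\dim\eta(W)=\alpha_j$. The remaining $2+\beta_j-\alpha_j$ boxes lie in column $j$. Thus $\type(F_{(j-1)n+2})=\mu^{(j)}$.

Finally, $\xi_j\in\nil(W)$ and (\ref{graded}) give
\[
x(F_{(j-1)n+2})\subset F_{(j-1)n}\qquad\mbox{and}\qquad x(F_{jn})\subset F_{(j-1)n+2}.
\]
The other subspaces of $F$ can be chosen freely between these, because the $E^j_a$ with $a\neq2$ are unconstrained in $\Con(\widetilde Y)$. Lemma \ref{L-strip} now gives (1) and $F\in\B^{T(Y)}$.
\end{proof}

\section{Calculation of two families of conormal directions}
\label{section-4}

\subsection{Four lines -- proof of Theorem \ref{T2}}
\label{section-4.1}
Here $n=m=4$ and $E=\C^2\oplus\C^2$. For a $2\times2$ matrix $A$, let $y_A\in\Gr(E,2)^4$ be the point given by
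\[
W_1=\C^2\oplus0,\quad W_2=\{(v,Av)\},\quad W_3=\{(v,v)\},\quad W_4=0\oplus\C^2.
\]
Let $\cU\subset\Gr(E,2)^4$ be the open set where $W_1,W_3,W_4$ are pairwise transversal and $W_2\cap W_4=0$. The group $\GL(E)$ is transitive on pairwise transversal triples, with stabilizer $\GL_2(\C)$. Hence
\[
\cU\cong\GL(E)\times^{\GL_2(\C)}\mathrm{M}_2(\C),
\]
where $\GL_2(\C)$ acts on $A$ by conjugation.

Let $Y_0=\Gr(E,2)^4$. Let $Y_1$ and $Y_2$ be the closures of the irreducible hypersurfaces of $\cU$ with respective equations
\[
\det A=0\qquad\mbox{and}\qquad\delta(A):=(\tr A)^2-4\det A=0.
\]
The use of the discriminant $\delta$ was suggested by the examples in \cite{KS,Williamson}, but no result of these papers is needed.

\begin{lemma}
\label{L-four}
\begin{enumerate}
\item The varieties $Y_0,Y_1,Y_2$ are admissible, and their tableaux have the respective words
\[
1234\ 1234\ 1234\ 1234,\qquad 1213\ 2434\ 1234\ 1234,\qquad 1213\ 1224\ 1334\ 2434.
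\]
\item Their conormal varieties meet pairwise in codimension one over $\cU$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a matrix $B$ commuting with $A$, put
\begin{align*}
\xi_1&=\begin{pmatrix}0&B(A-1)\\0&0\end{pmatrix},&
\xi_2&=\begin{pmatrix}-BA&B\\-BA^2&BA\end{pmatrix},\\
\xi_3&=\begin{pmatrix}BA&-BA\\BA&-BA\end{pmatrix},&
\xi_4&=\begin{pmatrix}0&0\\BA(A-1)&0\end{pmatrix}.
\end{align*}
Then $\xi_j\in\nil(W_j)$, so this is a covector at $y_A$. It vanishes on the tangent space to the $\GL(E)$-orbit, because $\sum_j\xi_j=0$. On a variation $\dot A$ of $A$ it takes the value $\tr(B\dot A)$. Therefore, at a smooth point $y_A$ of $Y_1$ or $Y_2$, the conormal line is obtained by letting $B$ run over the multiples of the gradient of the equation.

For $Y_1$, let $A$ have rank one. The gradient is the adjugate matrix $\adj A$. Then $BA=0$, so that
\[
\xi_2=-\xi_1=\begin{pmatrix}0&B\\0&0\end{pmatrix},\qquad\xi_3=\xi_4=0.
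\]
Condition (\ref{square-zero}) holds. We get $(\rho_j)=(1,0,0,0)$, and all $\alpha_j,\beta_j$ vanish.

For $Y_2$, let $A=a+\nu$, where $a$ is a scalar and $\nu\neq0$ is nilpotent. The gradient is $2\tr A-4\adj A=4\nu$. Thus $B^2=0$. All blocks of the $\xi_j$ lie in $B\,\C[A]$, so (\ref{square-zero}) holds. Since $BA=aB$, we find
\[
\eta_1=(a-1)\begin{pmatrix}0&B\\0&0\end{pmatrix},\quad
\eta_2=a\begin{pmatrix}-B&B\\-aB&B\end{pmatrix},\quad
\eta_3=a(1-a)\begin{pmatrix}0&0\\B&0\end{pmatrix}.
\]
For $B\neq0$ and $a\notin\{0,1\}$, this gives $(\rho_j)=(1,2,1,0)$. Using $\eta_1$ for $j=2$ and $\eta_3$ for $j=3$, we also get $(\alpha_j)=(\beta_j)=(0,1,1,0)$. Written by rows, the chain of Theorem \ref{T1}\,(1) is
\[
11\subset211\subset321\subset3311\subset4321\subset4332\subset4433\subset4444.
\]
For $Y_0$, all conormal vectors are zero. The three words in (1) follow.

The variety $\Con(Y_0)$ is the zero section, and it meets $\Con(Y_i)$ along the hypersurface $Y_i$ for $i=1,2$. Now let $A=\nu$ be nilpotent and nonzero. Then $y_A$ is a smooth point of both $Y_1$ and $Y_2$. As $\adj\nu=-\nu$, the two conormal lines at $y_A$ coincide. The translates of these points form a subset of codimension two in $\cU$, and $\Con(Y_1)\cap\Con(Y_2)$ contains a line bundle over it. This proves (2).
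\end{proof}

We also need the following theorem of van Leeuwen \cite{vanLeeuwen}, but only to name the tableaux in Theorem \ref{T2}\,(1). For a general $F\in\K^T$ and $p<q$, the Jordan type of $x$ on $F_q/F_p$ is the shape of the rectification, by jeu de taquin, of the skew subtableau of $T$ with entries $p+1,\ldots,q$.

\begin{proof}[Proof of Theorem \ref{T2}\,{\rm(1)}]
By Theorem \ref{T1} and Lemma \ref{L-four}, the components $\K_i:=\K^{T(Y_i)}$ have dimension $24$, and their pairwise intersections have dimension $23$. By (\ref{middle}) and by continuity, every $F\in\K_i$ satisfies
\[
F_2=W_1,\qquad F_{14}=(E\otimes\C[t]_{<3})\oplus W_4\,t^3
\]
for some $(W_1,W_4)\in\Gr(E,2)^2$. This defines $\GL(E)$-equivariant maps $\K_i\to\Gr(E,2)^2$. The transversal pairs form an open orbit of dimension $8$, with connected stabilizer. By Lemma \ref{L-four}\,(2), the intersections $\K_i\cap\K_j$ still have dimension $23$ over this orbit.

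Fix a transversal pair. Then
\[
F_{14}/F_2\cong(W_4\otimes\C[t]_{<4})\oplus\big(W_1\otimes(\C[t]_{<3}/\C)\big),
\]
on which $x$ induces an endomorphism $x'$ of type $(4,4,2,2)$. The subspaces $F_1$ and $F_{15}$ vary freely in $\K_i$. So the fiber of $\K_i$ over our pair is $\mathbb{P}^1\times\K'_i\times\mathbb{P}^1$, for a closed subset $\K'_i\subset\B_{x'}$.

This fiber is irreducible, since $\K_i$ is irreducible and the stabilizer is connected. Moreover $\dim\K'_i=24-8-2=14=\dim\B_{x'}$. Thus $\K'_0,\K'_1,\K'_2$ are components of $\B_{x'}$, and their pairwise intersections have dimension $23-8-2=13$.

By van Leeuwen's theorem, the tableau of $\K'_i$ is found by rectifying the entries $3,\ldots,14$ of $T(Y_i)$ and subtracting $2$ from each. The result is $T_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}\,{\rm(2)}]
Let $\mu$ be obtained from $\lambda$ by removing one box. For a standard tableau $T$ of shape $\mu$, let $T^+$ be obtained by putting $N$ in that box. By induction, it suffices to show that $T\mapsto T^+$ sends edges of $\Gamma_\mu$ to edges of $\Gamma_\lambda$.

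Let $\mathcal{H}$ be the variety of $x$-stable hyperplanes of type $\mu$. The map $F\mapsto F_{N-1}$ sends $\B^{T^+}$ onto $\mathcal{H}$, with all fibers isomorphic to $\B^T$. Hence $\dim\mathcal{H}=\dim\K^{T^+}-\dim\K^T$. Over every point of $\mathcal{H}$, the fiber of $\K^{S^+}\cap\K^{T^+}$ contains a copy of $\K^S\cap\K^T$. So if the latter has codimension one, then so does $\K^{S^+}\cap\K^{T^+}$.
\end{proof}

\subsection{Common transversals -- proof of Theorem \ref{T3}\,(1)--(2)}
\label{section-4.2}
Here $n=2r$, $r\geq2$, $m\geq2r+4$ and $Y=Y_{r,m}$. Let
\[
Q=\{(X,W_1,\ldots,W_m)\in\Gr(E,r)\times\Gr(E,2)^m:\dim(X\cap W_j)=1\mbox{ for all }j\}.
\]
This variety is smooth and irreducible. Its closure is defined by the conditions $X\cap W_j\neq0$ and projects onto $Y$. In particular, $Y$ is closed and irreducible.

At a point of $Q$, let $v_j$ span $X\cap W_j$, and let $w_j$ span the image of $W_j$ in $E/X$. Identifying $\nil(X)$ with $\Hom(E/X,X)$, we have
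\[
\cD_j:=\nil(X)\cap\nil(W_j)=\{v_j\otimes\varphi:\varphi\in(E/X)^*,\ \varphi(w_j)=0\}.
\]

\begin{lemma}
\label{L-direction}
At a general point of $Q$, the following hold.
\begin{enumerate}
\item The conormal space to $Y$ is $\cD:=\{(\xi_j)\in\bigoplus_j\cD_j:\sum_j\xi_j=0\}$.
\item Any $r+2$ of the spaces $\cD_j$ span $\nil(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pairs $(X,W)$ with $\dim(X\cap W)=1$ form a $\GL(E)$-orbit, whose conormal space at $(X,W)$ is $\{(-\xi,\xi):\xi\in\nil(X)\cap\nil(W)\}$. This orbit is smooth over $\Gr(E,r)$, and $Q$ is its $m$-fold fiber product. So the conormal space to $Q$ consists of the covectors $(-\sum_j\xi_j,\xi_1,\ldots,\xi_m)$ with $\xi_j\in\cD_j$. By generic smoothness, the tangent space to $Y$ is the image of the tangent space to $Q$. Hence $(\xi_j)$ is conormal to $Y$ if and only if $(0,\xi_1,\ldots,\xi_m)$ is conormal to $Q$.

(2) The annihilator of $\cD_j$ in $\Hom(X,E/X)$ is $\{\theta:\theta(v_j)\in\C w_j\}$. For $r+1$ indices, the $v_j$ and the $w_j$ form two projective frames. The corresponding conditions force $\theta$ to be a multiple of one isomorphism. One more general pair $(v_j,w_j)$ forces $\theta=0$.
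\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
(1) The product of two elements of $\nil(X)$ is zero, so $Y$ is admissible by Lemma \ref{L-direction}\,(1).

Let $j\leq\lceil m/2\rceil$. Then $m-j\geq r+2$, and Lemma \ref{L-direction}\,(2) shows that $\cD$ projects onto $\cD_1\oplus\cdots\oplus\cD_j$. Hence, for a general conormal vector, we have $\xi_i=v_i\otimes\varphi_i$ for $i\leq j$, where the triples $(v_i,\varphi_i,w_i)$ are general subject only to $\varphi_i(w_i)=0$. In particular the $v_i$ and $\varphi_i$ are general, and $\rho_j=\min(j,r)$. The map $\eta_{j-1}$ has rank $\min(j-1,r)$, and $(v_j,w_j)$ is general with respect to it. Thus $\alpha_j=\min(j-1,1)$ and $\beta_j=\min(j-1,r-1)$.

For $j>\lceil m/2\rceil$, we argue in the same way with the last indices, using $\eta_j=-(\xi_{j+1}+\cdots+\xi_m)$. This gives $\rho_j=\min(m-j,r)$, $\alpha_j=\min(m-j,1)$ and $\beta_j=\min(m-j,r-1)$.

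(2) We have $F(\bu)=F(\cE)$, where $\cE^j$ is the flag of $E$ obtained by taking the basis vectors in the order $\bu^j$. By Theorem \ref{T1}\,(3), this flag lies on $\K^{T(Y)}$ if and only if the set
\[
\{X\in\Gr(E,r):X\cap\langle e_{a_j},e_{b_j}\rangle\neq0\mbox{ for all }j\}
\]
is nonempty. This set is closed and stable under the diagonal torus. So it is nonempty if and only if it contains a coordinate subspace $\langle e_a:a\in R\rangle$. Such a subspace belongs to it exactly when $R$ meets every pair $\{a_j,b_j\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\,{\rm(1)}]
It is NP-complete to decide whether a graph with $n$ vertices has a set of $k$ vertices which meets every edge \cite{GJ}. We may assume that there is an edge and that $2\leq k\leq n$.

Adding an isolated vertex does not change the answer and raises $n-2k$ by one. Adding a disjoint triangle and replacing $k$ by $k+2$ does not change the answer and lowers $n-2k$ by one. So we may assume that $n=2k$. Put $r=k$, and list the edges, with repetitions if necessary, as $m\geq2r+4$ pairs $\{a_j,b_j\}$.

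Proposition \ref{P1}\,(1) and formulas (\ref{lambda-j})--(\ref{mu-j}) give $T(Y_{r,m})$ in polynomial time. Proposition \ref{P1}\,(2) then provides the reduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\,{\rm(2)}]
Let $(T,\bu)$ be an instance of problem (1), of shape $\lambda=(m^n)$. We pad it so that $\bu$ becomes a lattice word. Let $\mu_a=m(n-a)$ for $a\in[n]$, and let $R$ be the tableau with word $1^{\mu_1}2^{\mu_2}\cdots$. Since $\mu_a-\mu_{a+1}=m$, both $\bw(R)\bu$ and $\bw(R)\bw(T)$ are lattice words. Let $\widehat S$ and $\widehat T$ be the corresponding tableaux.

Let $\hat x$ be nilpotent of type $\mu+\lambda$, and put $U=\im\hat x^m$. Then $\hat x$ has type $\mu$ on $U$ and type $\lambda$ on the quotient by $U$. The flags passing through $U$ thus contain a copy of $\K^R\times\K^T$. This is a component of $\B_{\hat x}$, because the dimension formula is additive in the shape.

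For a flag $F$ in $\B^R\times\B^T$, the space $F_{|\mu|+p}$ is an extension of modules of types $\mu$ and $\nu$, where $\nu$ is the shape formed by the entries $1,\ldots,p$ of $T$. The type of such an extension is at most $\mu+\nu$ in the dominance order \cite[I.9 and II.4]{Macdonald}. Equality for all $p$ is therefore an open condition on $\B^R\times\B^T$, and it holds at the flag $F(\bw(\widehat T))$. Hence $\K^R\times\K^T=\K^{\widehat T}$.

It follows that $F(\bw(\widehat S))\in\K^{\widehat T}$ if and only if $F(\bu)\in\K^T$. We conclude by (F2).
\end{proof}

\section{On nonempty intersections of smooth components}
\label{section-5}

We now prove the rest of Theorem \ref{T3}. Section \ref{section-5.1} turns the intersection problem into a coloring problem. Section \ref{section-5.2} shows that colorings can simulate a system of particles on a line. Section \ref{section-5.3} encodes graph coloring in this system.

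\subsection{Adding a column}
\label{section-5.1}
The components in the next lemma are of the generalized Richardson kind studied by Fresse \cite{Fresse-special}, who showed that they are smooth. We need their coordinate flags as well.

\begin{lemma}
\label{L-pattern}
Let $\pi$ be a nested pattern. Then $\K^{T_\pi}$ is an iterated bundle of flag varieties, and $F(\bu)\in\K^{T_\pi}$ if and only if $\bu$ is a coloring of $\pi$.
\end{lemma}

\begin{proof}
We use induction on the number of blocks, the empty pattern being trivial. The largest size of a block is $n=\dim\ker x$. Among the blocks of size $n$, choose $B$ with $\max B-\min B$ minimal. A block lying between two elements of $B$ would also have size $n$, contrary to this choice. So $B$ is an interval $\{i+1,\ldots,i+n\}$.

Deleting $B$ and renumbering gives a nested pattern $\pi'$. The shape of $T_{\pi'}$ is the type of $x':=x|_{\im x}$. Let
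\[
Z=\{F\in\B_x:x(F_{i+n})\subset F_i\}.
\]
As $\dim\ker x=n$, a flag in $Z$ satisfies $x(F_{i+n})=F_i$ and $F_{i+n}=x^{-1}(F_i)$. Consider the map
\[
\phi:Z\to\B_{x'},\qquad F\mapsto(F_0,\ldots,F_i,x(F_{i+n+1}),\ldots,x(F_N)).
\]
A flag $F$ lies over $F'$ exactly when $F_p=F'_p$ for $p\leq i$ and $F_p=x^{-1}(F'_{p-n})$ for $p\geq i+n$. So $\phi$ is the bundle of complete flags of $x^{-1}(F'_i)/F'_i$. Its relative dimension is $n(n-1)/2=\dim\B_x-\dim\B_{x'}$. Hence $\K:=\phi^{-1}(\K^{T_{\pi'}})$ is a component of $\B_x$, and it is an iterated bundle of flag varieties.

The type of $x^{-1}(F'_p)$ is obtained from that of $F'_p$ by adding one box in each of the rows $1,\ldots,n$. By Lemma \ref{L-strip}, the word of $\K$ is therefore obtained by inserting $12\cdots n$ after the $i$-th letter of $\bw(T_{\pi'})$. So $\K=\K^{T_\pi}$.

Finally, $F(\bu)\in Z$ if and only if the letters $u_{i+1},\ldots,u_{i+n}$ are distinct. In that case $\phi(F(\bu))$ is the coordinate flag of the word obtained by deleting these letters. The last claim follows by induction.
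\end{proof}

Together with (F1), the lemma shows that, for nested patterns $\pi,\pi'$ with the same block sizes,
\begin{equation}
\label{common}
\K^{T_\pi}\cap\K^{T_{\pi'}}\neq\emptyset\quad\iff\quad\mbox{$\pi$ and $\pi'$ have a common coloring.}
\end{equation}

\subsection{Particles on a line}
\label{section-5.2}
A \emph{state} on $M$ sites is a sequence $(A_1,\ldots,A_M)$ of subsets of $[4]$. We call the elements of $[4]$ colors, and $\#A_i$ the \emph{size} of site $i$. For $|i-i'|=1$, to perform the \emph{move} $i\to i'$ is to choose a color in $A_i\setminus A_{i'}$ and to transfer it from $A_i$ to $A_{i'}$.

A \emph{program} consists of a vector of sizes $k^0\in\{0,\ldots,4\}^M$ and a list of $\ell\geq1$ moves. The moves determine the later vectors of sizes $k^1,\ldots,k^\ell$, which we require to lie in $\{0,\ldots,4\}^M$. A \emph{run} is a way of performing all the moves in order, starting from the state $([k^0_1],\ldots,[k^0_M])$. Readers familiar with \cite{CKM} will recognize the states of a ladder web for $\mathfrak{sl}_4$.

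\begin{lemma}
\label{L-program}
From a program one can compute, in polynomial time, two nested patterns with the same block sizes, the largest being $4$, which have a common coloring if and only if the program has a run.
\end{lemma}

\begin{proof}
Append to the program the opposite moves, in reverse order. This does not affect the existence of a run, since every move can be undone. So we may assume that $\ell\geq2$ and $k^\ell=k^0$, and look for runs which end in the initial state.

Let $\kappa=\sum_ik^0_i$. We divide the ground set into consecutive intervals
\[
U_1,\ U'_1,\ U_2,\ U'_2,\ \ldots,\ U'_{\ell-1},\ U_\ell,
\]
where $\#U_s=\kappa$ and $\#U'_s=4M-\kappa$. We cut them into consecutive, possibly empty, segments as follows:
\begin{itemize}
\item $U_s$ is cut into $I_{s,1},\ldots,I_{s,M}$, with $\#I_{s,i}=k^{s-1}_i$;
\item $U_s$ is also cut into $O_{s,1},\ldots,O_{s,M}$, with $\#O_{s,i}=k^s_i$;
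\item $U'_s$ is cut into $J_{s,M},\ldots,J_{s,1}$, in this order, with $\#J_{s,i}=4-k^s_i$.
\end{itemize}
Discarding empty sets, we put
\[
\pi=\{I_{1,i}\}\cup\{J_{s,i}\cup I_{s+1,i}\},\qquad
\pi'=\{O_{s,i}\cup J_{s,i}\}\cup\{O_{\ell,i}\},
\]
where $i\in[M]$ and $s\in[\ell-1]$. Both partitions are noncrossing, because the order of the $J_{s,i}$ is reversed. Only blocks of size $4$ lie between two elements of another block. So $\pi$ and $\pi'$ are nested patterns, and they have the same block sizes since $k^\ell=k^0$.

In a common coloring, each segment carries distinct colors. The segments $O_{s,i}$ and $I_{s+1,i}$ carry the same set $A^s_i$, namely the complement of the set carried by $J_{s,i}$. The segments $I_{1,i}$ and $O_{\ell,i}$ carry $A^0_i=A^\ell_i=[k^0_i]$. If the $s$-th move is $i\to i'$, the two cuttings of $U_s$ differ by passing one boundary point from segment $i$ to segment $i'$. Hence the states $A^0,\ldots,A^\ell$ form a run.

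Conversely, take a run $A^0,\ldots,A^\ell$ with $A^\ell=A^0$. Write the colors of $A^{s-1}_i$ on $I_{s,i}$, placing the color transferred by the $s$-th move at the boundary point. Write the complement of $A^s_i$ on $J_{s,i}$. This is a common coloring.
\end{proof}

\subsection{Graph coloring -- proof of Theorem \ref{T3}\,(3)}
\label{section-5.3}
Fix $q\geq1$. We use $12q+2$ sites and write sets without braces. The initial state consists of $q$ \emph{low registers}, then $q$ \emph{high registers}, then two sites equal to $12$. The registers are
\[
\mbox{low: }(1,\ 12,\ \emptyset,\ 12,\ \emptyset,\ 1),\qquad
\mbox{high: }(123,\ 1234,\ 12,\ 1234,\ 12,\ 123).
\]
Call a state \emph{regular} if it can be reached from the initial state by moves and has $6q$ sites of size $1$, two of size $2$ and $6q$ of size $3$.

\begin{lemma}
\label{L-regular}
In a regular state, every site is one of
\[
\{a\}\quad(a\in\{1,2\}),\qquad\{1,2\},\qquad\{1,2,b\}\quad(b\in\{3,4\}).
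\]
\end{lemma}

\begin{proof}
Moves preserve the sum $\sum_i\#(A_i\cap\{1,2\})$, whose initial value is $18q+4$. In a regular state we also have $\sum_i\min(\#A_i,2)=18q+4$. So $\#(A_i\cap\{1,2\})=\min(\#A_i,2)$ for every $i$.
\end{proof}

Reading the letters $a$ of the sites of size $1$ from left to right gives the \emph{low word} of a regular state. The letters $b$ of the sites of size $3$ give the \emph{high word}. We cut each of these words into $3q$ consecutive pairs, indexed lexicographically by $(v,c)\in[q]\times[3]$. A pair is \emph{mixed} if its two letters differ.

\begin{lemma}
\label{L-test}
Suppose that we are given the vector of sizes of a regular state, the index of a low pair and the index of a high pair. Then one can compute a list of $O(q^2)$ moves with the following properties, for every regular state with these sizes.
\begin{enumerate}
\item The moves can be performed if and only if at least one of the two pairs is mixed.
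\item However they are performed, the resulting state is regular and has the same mixed pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{L-regular}, two adjacent sites of different sizes are nested, say $A\subset A'$. Then $\#A'-\#A$ moves from the larger site to the smaller can be performed, and they necessarily exchange the two sets. Such an exchange preserves the low word and the high word.

By $O(q^2)$ exchanges, we bring to the left all sites of sizes $1$ and $3$ which precede the chosen pairs in their words, and to the right all those which follow them. We arrange the six remaining sites as
\[
(12,\ 12,\ a_1,\ a_2,\ 12b_1,\ 12b_2),
\]
where $a_1a_2$ and $b_1b_2$ are the chosen pairs. Number these sites from $1$ to $6$, and append the ten moves
\begin{gather*}
5\to4,\quad4\to3,\quad6\to5,\quad5\to4;\qquad4\to3,\quad3\to4;\\
3\to2,\quad2\to1,\quad4\to3,\quad3\to2.
\end{gather*}
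The sizes are $(2,2,3,1,2,2)$ after the fifth move and $(3,3,1,1,2,2)$ at the end.

Suppose that the moves are performed in some way. The final state is regular. The multiset of colors on the six sites has not changed. So, by Lemma \ref{L-regular}, their low letters are still $a_1,a_2$ and their high letters are still $b_1,b_2$, up to order. This proves (2).

Sites $5$ and $6$ end as $12$, and they are not touched after the fourth move. Sites $1$ and $2$ start as $12$, and they are not touched before the seventh move. Therefore, after the fifth move, sites $3$ and $4$ together hold exactly $a_1,a_2,b_1,b_2$. Site $3$ then holds three distinct colors, so $a_1\neq a_2$ or $b_1\neq b_2$.

Conversely, suppose that one of the pairs is mixed. Use the first four moves to carry $b_1$ to site $3$ and $b_2$ to site $4$. These sites now hold the distinct sets $\{a_1,b_1\}$ and $\{a_2,b_2\}$, so some color can be moved from site $4$ to site $3$ and back. Use the last four moves to carry $b_1$ to site $1$ and $b_2$ to site $2$. This proves (1).
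\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\,{\rm(3)} and of the last assertions]
Smoothness is part of Lemma \ref{L-pattern}. By (\ref{common}), the restricted problem lies in NP: a certificate consists of the two patterns and a common coloring.

For hardness, we reduce from $3$-colorability of a graph $G$ with vertex set $[q]$, which is NP-complete \cite{GJ}. By Lemma \ref{L-program} and (\ref{common}), it is enough to construct, in polynomial time, a program which has a run if and only if $G$ is $3$-colorable.

The program starts from the initial state above. In each register, it makes a move from the second site to the third and a move from the fourth site to the fifth. The state is then regular. The possible words of a low register are
\[
11\,|\,21\,|\,21,\qquad12\,|\,11\,|\,21,\qquad12\,|\,12\,|\,11,\qquad11\,|\,22\,|\,11.
\]
Those of a high register are obtained by adding $2$ to each letter, and the choices in different registers are independent.

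Let $L_v$, resp. $H_v$, be the set of $c\in[3]$ such that the low, resp. high, pair of index $(v,c)$ is not mixed. The list shows that these sets are always nonempty, and that they can be chosen to be arbitrary singletons.

Next, the program applies Lemma \ref{L-test} to the low pair $(v,c)$ and the high pair $(v',c')$ in each of the following cases:
\begin{itemize}
\item $v=v'$ and $c\neq c'$;
\item $\{v,v'\}$ is an edge of $G$ and $c=c'$.
\end{itemize}
These steps do not change the sets $L_v$ and $H_v$. Such a step can be performed unless $c\in L_v$ and $c'\in H_{v'}$.

All steps of the first kind can be performed exactly when, for each $v$, the sets $L_v$ and $H_v$ equal the same singleton $\{c_v\}$. All steps of the second kind can then be performed exactly when $v\mapsto c_v$ is a proper coloring of $G$. The program has $O(q^4)$ moves, which completes the reduction.
\end{proof}

\subsection{Further remarks}

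(a) Theorem \ref{T2} shows that an edge of $\Gamma_\lambda$ need not be an edge of the $W$-graph. We do not decide whether every edge of the $W$-graph is an edge of $\Gamma_\lambda$, nor whether $N=12$ is the smallest size of a counterexample.

(b) In the cases solved in \cite{Fresse-unified}, the relation $F(\bu)\notin\K^T$ is always witnessed by the failure of a dominance relation between two Young diagrams. By Theorem \ref{T3}\,(1), no system of witnesses of polynomial size, checkable in polynomial time, exists for all shapes unless $\mathrm{NP}=\mathrm{coNP}$.

(c) For two Jordan blocks, question (C) is answered by a simple rule on cup diagrams \cite{Fung}. For four blocks it is NP-hard by Theorem \ref{T3}. We leave the case of three blocks open.

\end{document}
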